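\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand\bE{\mathbb{E}}
\newcommand\bP{\mathbb{P}}
\newcommand\fE{\mathbf{E}}
\newcommand\fP{\mathbf{P}}
\newcommand\fR{\mathbf{R}}
\newcommand\cD{\mathcal{D}}
\newcommand\cF{\mathcal{F}}
\newcommand\cO{\mathcal{O}}
\newcommand\cP{\mathcal{P}}

\begin{document}

\title[Krylov--Safonov estimates for SPDEs]
{Krylov--Safonov estimates for stochastic partial differential equations with gradient noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{60H15, 35B65, 35B45, 35K10, 42B20}
\keywords{Stochastic partial differential equation, measurable coefficients, H\"older estimate, mean oscillation, hypercontractivity}

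\begin{abstract}
We determine when the H\"older estimate of Krylov and Safonov holds for
$$
du=(a^{ij}u_{x^ix^j}+f)\,dt+(\sigma^{ik}u_{x^i}+g^k)\,dW^k_t
$$
under the usual stochastic parabolicity condition. If $a$ is nonrandom, the estimate holds with no regularity of $a$ or of the random coefficient $\sigma$. If $a$ is random, it holds when $\sigma$ is Lipschitz in $x$. It then fails under every weaker modulus of continuity of $\sigma$, even for $a$ arbitrarily close to the identity and $\sigma$ arbitrarily small. The first result rests on a mean oscillation estimate for stochastic integrals whose kernel obeys no derivative bounds. As an application we obtain H\"older estimates for two classes of nonlinear equations.
\end{abstract}

\maketitle

\section{introduction}

The theorem of Krylov and Safonov \cite{KS} states that solutions of
\begin{equation}\label{det}
u_t=a^{ij}(t,x)u_{x^ix^j}+f
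\end{equation}
are H\"older continuous, with an estimate that depends on $a$ only through its ellipticity constant. Because the coefficients may be merely measurable, the estimate applies to linearized equations, and the regularity theory of fully nonlinear equations is built on it. It is natural to ask whether the same is true for
\begin{equation}\label{eqn}
du=(a^{ij}u_{x^ix^j}+f)\,dt+(\sigma^{ik}u_{x^i}+g^k)\,dW^k_t .
\end{equation}
The gradient noise has the same parabolic scaling as the second-order term, so it is not a lower order perturbation.

The $L_p$-theory \cite{Kr99} and the Schauder theory \cite{DL} of \eqref{eqn} give estimates that depend on the continuity of $a$ and $\sigma$ in $x$. Work on measurable coefficients has concentrated on the divergence form. There, H\"older continuity for $\sigma=0$ was proved in \cite{DMH,HWW}. For measurable $\sigma$, Dareiotis and Gerencs\'er \cite{DG} obtained local boundedness, a weak Harnack inequality and almost sure continuity at each fixed point. Agresti, Sauerbrey and Veraar \cite{ASV} obtained H\"older continuity for smooth $\sigma$ by removing the noise with a stochastic flow. The energy methods of \cite{HWW,DG} are not available for \eqref{eqn}. The flow method is, but the transformed equation contains second derivatives of the flow, so it needs at least two derivatives of $\sigma$. To our knowledge, the question for \eqref{eqn} with rougher $\sigma$ has been open.

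We answer it in this article. The answer depends on whether $a$ is random.
\begin{itemize}
\item[(i)] If $a$ is nonrandom, the estimate holds for measurable $a$ and measurable predictable $\sigma$ (Theorem \ref{thm1}).
\item[(ii)] If $a$ is predictable and measurable, it holds for Lipschitz $\sigma$ (Theorem \ref{thm2}).
\item[(iii)] In (ii), no weaker modulus of continuity of $\sigma$ suffices (Theorem \ref{thm3}).
\end{itemize}

Our approach to (i) has a parallel in the stochastic Calder\'on--Zygmund theory of I.~Kim and K.-H.~Kim \cite{KK}; see \cite{LV} for its later development. They pass from a stochastic integral to its quadratic variation, and estimate mean oscillations by cutting the data into a near part and a far part. The near part is controlled by an $L_2$-bound. The far part is controlled by an integral condition on the kernel, the stochastic H\"ormander condition, so no bound on derivatives of the kernel is used. This suits \eqref{eqn}. If $P_{\tau,t}$ is the evolution family of \eqref{det}, then $u$ contains the integral
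$$
\int_s^t P_{\tau,t}(\sigma^{ik}u_{x^i}+g^k)\,dW^k_\tau ,
$$
and for measurable $a$ the kernel of $P_{\tau,t}$ has no derivative bounds.

Our argument also has a near and a far part, but differs in two ways. First, the integrand contains $u_x$, so the far part is itself a solution of the homogeneous stochastic equation. The H\"ormander condition is therefore replaced by a decay estimate for that equation (Theorem \ref{decay}), which is iterated in the manner of Campanato. Second, to get continuous paths, some moment of the oscillation must decay faster than a large power of the radius. We obtain this from forward and reverse hypercontractivity, using the martingale argument of Neveu \cite{Ne}; reverse inequalities of this kind go back to Borell \cite{Bo}. For (ii) we use a change of variables of Zvonkin's type \cite{Zv}, whose second derivatives are controlled by stochastic maximal $L_p$-regularity. For (iii) we add a small and fast corrugation, in the spirit of Nash \cite{Na}.

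The results are stated in Section 2. Section 3 contains the decay estimate, and Section 4 the proof of (i). Statements (ii) and (iii) are proved in Section 5. Section 6 gives the applications to nonlinear equations.

We close with some notation. Repeated indices are summed. $B_R$ is the ball of radius $R$ in $\fR^d$ centered at $0$. We write $u_x$ and $u_{xx}$ for the gradient and the Hessian, $A:B=A^{ij}B^{ij}$, and $z_-=\max(-z,0)$. The norm of $l_2$ is denoted by $|\cdot|$. H\"older spaces $C^\alpha$ in $(t,x)$ refer to the Euclidean distance. The letter $N$ stands for constants that may change from line to line.

\section{main results}

Let $(\Omega,\cF,\bP)$ be a probability space with a filtration $\{\cF_t\}$ satisfying the usual conditions. Let $\cP$ be the predictable $\sigma$-algebra and $W^1,W^2,\dots$ independent $\{\cF_t\}$-Wiener processes. We put $\bE_s=\bE(\,\cdot\,|\cF_s)$, $\bP_s=\bP(\,\cdot\,|\cF_s)$ and
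$$
Q=(0,2)\times B_4,\qquad Q'=(1,2)\times B_1 .
$$
Each $\sigma^i=(\sigma^{ik})_{k\ge1}$ is $l_2$-valued. We write $\sigma\cdot\xi=\sigma^i\xi^i$ and $\Sigma^{ij}=\frac12\sigma^{ik}\sigma^{jk}$.

\begin{assumption}[Stochastic parabolicity]\label{as}
The symmetric matrix $a$ and the coefficient $\sigma$ are $\cP\otimes\mathcal B(B_4)$-measurable. There is $\delta\in(0,1]$ such that for all $\omega,t,x$ and $\xi\in\fR^d$,
\begin{equation}\label{par}
\delta|\xi|^2+\tfrac12|\sigma\cdot\xi|^2\le a^{ij}\xi^i\xi^j\le\delta^{-1}|\xi|^2 .
\end{equation}
\end{assumption}

\begin{defn}
Let $p\ge2$, and let $f$ and the $l_2$-valued $g$ be predictable and in $L_p(\Omega\times Q)$. We call $u\in L_p(\Omega\times(0,2),\cP;W^2_p(B_4))$ a $W^2_p$-solution of \eqref{eqn} if there is $u_0\in L_p(\Omega,\cF_0;L_p(B_4))$ such that for each $\phi\in C_0^\infty(B_4)$ and almost all $(\omega,t)$,
$$
(u(t),\phi)=(u_0,\phi)+\int_0^t(a:u_{xx}+f,\phi)\,ds+\int_0^t(\sigma^{ik}u_{x^i}+g^k,\phi)\,dW^k_s .
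$$
\end{defn}

H\"older norms below refer to the continuous version of $u$, whose existence is part of each statement. Our first theorem needs no regularity of the coefficients.

\begin{thm}\label{thm1}
Suppose that Assumption \ref{as} holds and that $a$ is nonrandom. There is $q_0=q_0(d,\delta)$ such that, for $q\ge q_0$ and $p=q(d+1)$, every $W^2_p$-solution of \eqref{eqn} satisfies
$$
\bE\|u\|^q_{C^{1/q}(Q')}\le N(d,\delta,q)\,\bE\Big(\|u\|^q_{L_p(Q)}+\|f\|^q_{L_p(Q)}+\|g\|^q_{L_p(Q)}\Big).
$$
\end{thm}

The next two theorems concern random $a$.

\begin{thm}\label{thm2}
Suppose that Assumption \ref{as} holds and that $|\sigma(t,x)-\sigma(t,y)|\le K|x-y|$. There is $\alpha=\alpha(d,\delta)>0$ such that, for $p\ge4d+8$, every $W^2_p$-solution of \eqref{eqn} with $g_x\in L_p(\Omega\times Q)$ satisfies
$$
\Big(\bE\|u\|^{p/2}_{C^{\alpha}(Q')}\Big)^2\le N(d,\delta,K,p)\,\bE\int_Q\big(|u|^p+|f|^p+|g|^p+|g_x|^p\big)\,dx\,dt .
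$$
\end{thm}

\begin{thm}\label{thm3}
Let $\varkappa$ be a concave nondecreasing function on $(0,\infty)$ with $\varkappa(r)\to0$ and $\varkappa(r)/r\to\infty$ as $r\downarrow0$. Let $\bar u\in C^\infty(\bar Q)$ be any nonrandom function with $\bar u_{x^1}>0$ on $\bar Q$, and let $\varepsilon>0$. Then there are predictable $a$ and $\sigma$ with
$$
|a-I|\le\varepsilon,\qquad|\sigma|\le\varepsilon,\qquad|\sigma(t,x)-\sigma(t,y)|\le\varkappa(|x-y|),
$$
and a continuous $u$ with $|u-\bar u|\le\varepsilon$ on $\Omega\times Q$, which is a $W^2_p$-solution of \eqref{eqn} with $f=g=0$ for every $p<\infty$.
\end{thm}

\begin{remark}
Take $\bar u=\arctan(nx^1)$ and $\varepsilon=1/4$ in Theorem \ref{thm3}. Then Assumption \ref{as} holds with $\delta=1/2$, and $|u|\le2$. For large $n$ we have $u(t,n^{-1/2}e_1)-u(t,0)\ge1$ for all $\omega$ and $t$. So these solutions have no common modulus of continuity, even with positive probability. A concave modulus either is $O(r)$ or satisfies $\varkappa(r)/r\to\infty$. Hence Theorems \ref{thm2} and \ref{thm3} decide the question for every concave modulus.
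\end{remark}

\begin{remark}
Like the estimate of \cite{KS}, Theorems \ref{thm1} and \ref{thm2} are a priori estimates. We do not claim solvability in $W^2_p$, which can fail already for \eqref{det}. The exponent in Theorem \ref{thm1} decreases as the order of the moment grows.
\end{remark}

\section{Decay of mean oscillation}

In this section $a$ is nonrandom, is defined on $\fR^{d+1}$, and has bounded derivatives of all orders. The coefficient $\sigma$ is defined for $x\in\fR^d$ and has bounded $x$-derivatives of all orders, and \eqref{par} holds. No constant will depend on these derivatives. Unless stated otherwise, $N=N(d,\delta)$.

Let $L=a^{ij}D_{ij}$, and let $P_{s,t}h$ be the bounded solution of $v_t=Lv$, $v(s)=h$. Each map $h\mapsto P_{s,t}h(x)$ is integration against a probability measure. Suppose $V$ is adapted, has two bounded continuous $x$-derivatives, and satisfies $dV=F\,d\tau+G^k\,dW^k_\tau$ with $\int_s^t\sup_x(|F|+|G|^2)\,d\tau<\infty$. The kernel of $P_{\tau,t}$ is nonrandom and solves the adjoint equation in $\tau$. Thus It\^o's formula and the stochastic Fubini theorem give, for fixed $(t,x)$ and $\tau\in[s,t]$,
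\begin{equation}\label{ito}
d\big(P_{\tau,t}V(\tau)(x)\big)=P_{\tau,t}(F-LV)(x)\,d\tau+P_{\tau,t}G^k(x)\,dW^k_\tau .
\end{equation}
This is where we use that $a$ is nonrandom.

An adapted field is \emph{regular} on $[s,2]$ if its $x$-derivatives of order at most three are almost surely bounded and continuous on $[s,2]\times\fR^d$. An $\cF_s$-measurable field $h$ is \emph{admissible} if for each $\omega$ it is a constant plus a function in $C_0^\infty(\fR^d)$. For admissible $h$, the problem
\begin{equation}\label{hom}
dw=Lw\,dt+\sigma^{ik}w_{x^i}\,dW^k_t,\qquad w(s)=h,
\end{equation}
has a regular solution. To see this, subtract the constant and apply \cite[Theorems 5.1 and 7.2]{Kr99} on $\cF_s$-measurable events where a fixed high Sobolev norm of the data is bounded. Linear combinations of regular solutions with $\cF_s$-measurable coefficients are again regular solutions.

Fix $(t_0,x_0)$. For $r>0$ define a probability measure $m_r$ on $\fR^d$ by
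$$
\int H\,dm_r:=c_d\,r^{-d}\int_{\fR^d}e^{-|z-x_0|/r}\,P_{t_0-r^2,\,t_0+r^2}H(z)\,dz ,
$$
where $c_d$ is the normalizing constant. For $q>2$ and bounded $h$, the mean oscillation of $h$ at scale $r$ is
$$
\cO_r(h):=\min_{c\in\fR}\int|h-c|^q\,dm_r .
$$
The minimizer is unique. It is $\cF_s$-measurable when $h$ is.

The main result of this section is the following. It plays the part of the stochastic H\"ormander condition of \cite{KK}. Its point is that $\gamma$ may be as small as we like while the ratio of the radii stays fixed.

\begin{thm}[Decay of mean oscillation]\label{decay}
For every $\gamma>0$ there is $q_1=q_1(d,\delta,\gamma)$ with the following property. Let $q\ge q_1$ and $0\le s=t_0-r^2<t_0\le2$, and let $w$ be a regular solution of \eqref{hom} with admissible $h$. Then
$$
\bE_s\,\cO_{r/2}\big(w(t_0-r^2/4)\big)\le\gamma\,\cO_r(h).
$$
\end{thm}

We prove it after three lemmas. The first lists all that we use about the kernel.

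\begin{lemma}\label{kernel}
Let $H\ge0$ be a bounded Borel function.

(i) For $R>0$ we have $P_{s,t}1_{\{|\cdot-x|\ge R\}}(x)\le2d\exp\big(-\delta R^2/(4d(t-s))\big)$.

(ii) For $s<t_1<t_2$ and $x,y\in\fR^d$,
$$
P_{s,t_1}H(y)\le\exp\Big[N\Big(1+\frac{|x-y|^2}{t_2-t_1}+\frac{t_2-t_1}{t_1-s}\Big)\Big]P_{s,t_2}H(x).
$$

(iii) If $F\ge0$ is Borel and $t-s\le2$, then
$$
\int_s^tP_{\tau,t}F(\tau,\cdot)(x)\,d\tau\le N\|F\|_{L_{d+1}((s,t)\times\fR^d)} .
$$
\end{lemma}

\begin{proof}
The function $\exp(\xi\cdot y+\delta^{-1}|\xi|^2(t-s))$ is a supersolution. Taking $\xi$ along the coordinate axes and using Chebyshev's inequality gives (i). Part (ii) is the Harnack inequality of \cite{KS}, chained as in \cite{Mo}. Indeed, divide the segment from $(t_1,y)$ to $(t_2,x)$ into $n$ equal steps, with $n$ comparable to the expression in square brackets. Each step then has duration $\Delta\le t_1-s$ and spatial length at most $\sqrt\Delta$, so it costs a factor $N$. Part (iii) is Krylov's estimate \cite[Chapter 2]{Kr80}.
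\end{proof}

\begin{lemma}\label{meas}
Let $s=t_0-r^2$ and let $H\ge0$ be bounded and Borel. Then
\begin{align}
&P_{s,t}H(y)\le Ne^{|y-x_0|/r}\int H\,dm_r\qquad\text{for }t_0-r^2/2\le t\le t_0,\label{m1}\\
&\int e^{3|y-x_0|/(2r)}\,m_{r/2}(dy)\le N.\label{m2}
\end{align}
\end{lemma}

\begin{proof}
By Lemma \ref{kernel}(ii), $P_{s,t}H(y)\le NP_{s,t_0+r^2}H(z)$ whenever $|z-y|\le r$. Averaging over these $z$ gives \eqref{m1}. For \eqref{m2}, write $|y-x_0|\le|y-z|+|z-x_0|$, where $z$ is the variable in the definition of $m_{r/2}$. The integral in $y$ is bounded by Lemma \ref{kernel}(i). The integral in $z$ converges because the weight is $e^{-2|z-x_0|/r}$.
\end{proof}

Put $\lambda=\delta^2/2\le1/2$. By \eqref{par} we have $|\sigma\cdot\xi|^2\le2\delta^{-1}|\xi|^2$, and hence
\begin{equation}\label{lam}
(a-\Sigma)^{ij}\xi^i\xi^j\ge\lambda|\sigma\cdot\xi|^2 .
\end{equation}

\begin{lemma}[Hypercontractivity]\label{hyp}
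Let $w$ be a regular solution of \eqref{hom}, $s<t\le2$ and $x\in\fR^d$.

(i) If $\varphi\ge0$ is convex, then $\bE_s\varphi(w(t,x))\le P_{s,t}\varphi(h)(x)$. In particular, $h\ge0$ implies $w\ge0$.

(ii) If $q>2$, then $\bE_s|w(t,x)|^{q(1+\lambda)}\le\big(P_{s,t}|h|^q(x)\big)^{1+\lambda}$.

(iii) If $h\ge0$ and $\eta>0$, then $\bP_s\big(w(t,x)\le\eta\big)\le\eta^{\lambda/2}/P_{s,t}h^{\lambda/2}(x)$.
\end{lemma}

\begin{proof}
For $\varphi\in C^2$ put $M_\tau=P_{\tau,t}\varphi(w(\tau))(x)$. By It\^o's formula and \eqref{ito}, $dM=-D\,d\tau+G^k\,dW^k_\tau$, where
$$
D=P_{\tau,t}\big[\varphi''(w)(a-\Sigma)^{ij}w_{x^i}w_{x^j}\big](x),\qquad
G=P_{\tau,t}\big[\varphi'(w)\,\sigma\cdot w_x\big](x).
$$
If $\varphi\ge0$ is convex, then $M$ is a nonnegative local supermartingale, and Fatou's lemma gives (i). General convex $\varphi$ are treated by mollification. The last claim of (i) is the case $\varphi(z)=z_-$.

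Now suppose that $\varphi''$ has constant sign and $(\varphi')^2\le\theta\varphi|\varphi''|$. By the Cauchy--Schwarz inequality and \eqref{lam},
\begin{equation}\label{GD}
|G|^2\le\theta M\,P_{\tau,t}\big[|\varphi''(w)|\,|\sigma\cdot w_x|^2\big](x)\le\theta\lambda^{-1}M|D| .
\end{equation}

For (ii) take $\varphi(z)=|z|^q$. Then $D\ge0$ and we may take $\theta=2$. For $\varepsilon>0$, the drift of $(M+\varepsilon)^{1+\lambda}$ is
$$
(1+\lambda)(M+\varepsilon)^{\lambda-1}\Big[-(M+\varepsilon)D+\frac\lambda2|G|^2\Big],
$$
which is nonpositive by \eqref{GD}. Apply Fatou's lemma and let $\varepsilon\downarrow0$.

For (iii) take $\varphi(z)=(z+\varepsilon)^{\lambda/2}$ on $[0,\infty)$. Then $D\le0$ and we may take $\theta=\lambda$. The drift of $1/M$ is $-|D|M^{-2}+|G|^2M^{-3}$, which is nonpositive by \eqref{GD}. Hence
$$
\bE_s(w(t,x)+\varepsilon)^{-\lambda/2}\le1/P_{s,t}h^{\lambda/2}(x).
$$
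Apply Chebyshev's inequality and let $\varepsilon\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{decay}]
Put $s'=t_0-r^2/4$ and let $c$ be the minimizer in $\cO_r(h)$. On the event $\cO_r(h)=0$, Lemma \ref{hyp}(i) and \eqref{m1} give $w(s')=c$, and there is nothing to prove. On its complement we replace $w$ by $\pm(w-c)/\cO_r(h)^{1/q}$, with an $\cF_s$-measurable sign. We may thus assume that
$$
\int|h|^q\,dm_r=1,\qquad P_{s,t_0-r^2/2}1_A(x_0)\ge\tfrac12,\qquad\text{where }A=\{h\ge0\}.
$$
Write $U(y)=w(s',y)$, $\fE Y=\bE_s\int Y\,dm_{r/2}$ and $\fP(E)=\fE1_E$. It suffices to find a constant $\kappa$ with $\fE|U-\kappa|^q\le\gamma$.

\emph{Step 1. Higher integrability.} By Lemma \ref{hyp}(ii), Lemma \ref{meas} and $1+\lambda\le3/2$,
\begin{equation}\label{ui}
\fE|U|^{q(1+\lambda)}\le N\int e^{(1+\lambda)|y-x_0|/r}\,m_{r/2}(dy)\le N .
\end{equation}
The constant does not depend on $q$.

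\emph{Step 2. $U$ is rarely close to $-1$.} We claim that for $R\ge1$ and $0<\eta<1/2$,
\begin{equation}\label{small}
\fP(U<\eta-1)\le Ne^{-R}+N\eta^{\lambda/2}e^{NR^2}+\frac N{q\eta}.
\end{equation}
Choose a smooth $\psi$ with $\frac121_{[0,\infty)}\le\psi\le\frac121_{(-1/2,\infty)}$. Let $\tilde w$ be a regular solution of \eqref{hom} with the admissible data $\psi(h)$, and put $\tilde U=\tilde w(s')$. By Lemma \ref{kernel}(ii),
$$
P_{s,s'}\psi(h)^{\lambda/2}(y)\ge\tfrac12P_{s,s'}1_A(y)\ge e^{-NR^2}\qquad\text{if }|y-x_0|\le Rr .
$$
Hence Lemma \ref{hyp}(iii) and \eqref{m2} give
$$
\fP(\tilde U\le2\eta)\le Ne^{-R}+N\eta^{\lambda/2}e^{NR^2}.
$$
Next, $1+w-\tilde w$ is a regular solution. By the choice of $\psi$ and Bernoulli's inequality, its data satisfy
$$
(1+h-\psi(h))_-=(1+h)_-\le|h|^q/q .
$$
Therefore $\fE(1+U-\tilde U)_-\le N/q$, by Lemma \ref{hyp}(i) and Lemma \ref{meas}. If $U<\eta-1$, then either $\tilde U\le2\eta$ or $(1+U-\tilde U)_->\eta$. This proves \eqref{small}.

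\emph{Step 3. A shift of size $1/q$.} Let $J\ge1$, $q\ge2J/\eta$ and $\kappa=J/q$, so that $\kappa\le\eta/2$. For real $z$,
$$
|z-\kappa|^q\le
\begin{cases}
2^{-q\lambda}|z|^{q(1+\lambda)}&\text{if }z>2,\\
e^{-J/2}|z|^q&\text{if }\kappa\le z\le2,\\
(1-\eta/2)^q&\text{if }\eta-1\le z<\kappa,\\
e^{2J}|z|^q&\text{if }z<\eta-1 .
\end{cases}
$$
The second line uses $z-\kappa\le(1-\kappa/2)z$, and the last uses $|z|+\kappa\le(1+2\kappa)|z|$. By \eqref{ui} and H\"older's inequality,
$$
\fE|U-\kappa|^q\le N2^{-q\lambda}+Ne^{-J/2}+(1-\eta/2)^q+Ne^{2J}\,\fP(U<\eta-1)^{\lambda/(1+\lambda)} .
$$
Now choose $J$ large, then $R$ large, then $\eta$ small, and finally $q_1$ large. By \eqref{small}, the right-hand side is at most $\gamma$ for all $q\ge q_1$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

In this section $N$ may also depend on $q$. We first estimate the near part, for coefficients as in Section 3.

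\begin{lemma}\label{near}
Let $q\ge4$. Let $\zeta(t,x)$ be smooth with $0\le\zeta\le1$ and with compact support in $[s,2]\times\fR^d$, and let $S$ be the support of $|\zeta_t|+|\zeta_x|$. Suppose that, in a neighborhood of the support of $\zeta$, the fields $z,z_x,z_{xx}$ are continuous and $z$ satisfies \eqref{eqn}. If $\zeta z=0$ at time $s$, then for $s<t\le2$ and $\ell=t-s$,
$$
\bE|\zeta z|^q(t,x)\le N\,\bE\int_s^tP_{\tau,t}\Big[\ell^{q/2-1}\big(|\zeta f|^q+|\zeta g|^q\big)+1_S|z|^q\Big](x)\,d\tau ,
$$
where $N=N(d,\delta,q,\zeta)$.
\end{lemma}

\begin{proof}
Let $V=\zeta^q|z|^q$. By It\^o's formula, the drift of $V$ minus $LV$ equals
\begin{align*}
&q\zeta^q|z|^{q-2}zf-q(q-1)\zeta^q|z|^{q-2}\Big(a^{ij}z_{x^i}z_{x^j}-\tfrac12|\sigma\cdot z_x+g|^2\Big)\\
&\qquad+|z|^q(\partial_t-L)\zeta^q-2a^{ij}(\zeta^q)_{x^i}(|z|^q)_{x^j}.
\end{align*}
By \eqref{par}, the expression in large parentheses is at least $\frac\delta2|z_x|^2-N|g|^2$. The last term is at most $\frac\delta2q(q-1)\zeta^q|z|^{q-2}|z_x|^2+N1_S|z|^q$. So the whole sum is at most
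\begin{align*}
&N\big(|\zeta z|^{q-1}|\zeta f|+|\zeta z|^{q-2}|\zeta g|^2+1_S|z|^q\big)\\
&\qquad\le\ell^{-1}V+N\ell^{q/2-1}\big(|\zeta f|^q+|\zeta g|^q\big)+N1_S|z|^q,
\end{align*}
by Young's inequality and $\ell\le2$. Apply \eqref{ito} to $e^{-(\tau-s)/\ell}V$, localize, and use Fatou's lemma.
\end{proof}

Let $q_0$ be the larger of $2d+8$ and $q_1(d,\delta,2^{-2d-7})$. Fix $q\ge q_0$ and $p=q(d+1)$.

\emph{Step 1. Smoothing.} Extend $(a,\sigma)$ by $(I,0)$ outside $Q$. Mollify it in $(t,x)$ at scale $1/n$, with a nonnegative kernel supported in $\{t>0\}$, and call the result $(a_n,\sigma_n)$. Then $\sigma_n$ is predictable. The pairs satisfying \eqref{par} form a closed convex set, so $(a_n,\sigma_n)$ is as in Section 3.

Let the superscript $(n)$ denote mollification in $x$ alone. For large $n$, the field $u^{(n)}$ has a version that is continuous in $t$ together with all its $x$-derivatives. On $B_{7/2}$ it solves \eqref{eqn} with coefficients $a_n,\sigma_n$ and free terms
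\begin{equation}\label{moll}
f_n=(a:u_{xx}+f)^{(n)}-a_n:u^{(n)}_{xx},\qquad g_n=(\sigma\cdot u_x+g)^{(n)}-\sigma_n\cdot u^{(n)}_x .
\end{equation}
Since $(a_n,\sigma_n)\to(a,\sigma)$ boundedly in measure, $(u^{(n)},f_n,g_n)\to(u,f,g)$ in $L_p(\Omega\times(0,2)\times B_{7/2})$. H\"older norms are lower semicontinuous under almost everywhere convergence. By Fatou's lemma along a subsequence, it is enough to prove the estimate for $u^{(n)}$. We drop the index $n$ and put
$$
\cD=\bE\big(\|u\|_p^q+\|f\|_p^q+\|g\|_p^q\big),
$$
where the norms are those of $L_p((0,2)\times B_{7/2})$.

\emph{Step 2. A moment bound.} Choose a cutoff $\zeta_0$ supported in $\{t\ge1/4\}\times B_{7/2}$ and equal to $1$ on $[1/2,2]\times B_3$. Set $v=\zeta_0u$. Lemma \ref{near} and Lemma \ref{kernel}(iii) give
\begin{equation}\label{mom}
\sup_{t\le2,\ x\in\fR^d}\bE|v(t,x)|^q\le N\cD .
\end{equation}

\emph{Step 3. The near and far parts.} Fix $(t_0,x_0)\in\bar Q'$ and $r\le1/2$, and let $s=t_0-r^2\ge3/4$. Write $v=w+z$ on $[s,2]$, where $w$ is a regular solution of \eqref{hom} with the admissible data $v(s)$. By Lemma \ref{hyp}(i), the bound \eqref{mom} holds for $w$, and hence for $z$.

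The field $z$ vanishes at time $s$ and solves \eqref{eqn} in $B_3$. Apply Lemma \ref{near} with a cutoff $\zeta(x)$ supported in $B_3$ and equal to $1$ on $B_2$. We bound the terms with $f$ and $g$ by Lemma \ref{kernel}(iii). We bound the term with $1_S$ by Lemma \ref{kernel}(i) and \eqref{mom} for $z$. For $s\le t\le t_0$ and $|y|\le3/2$ this gives
\begin{equation}\label{z1}
\bE|z(t,y)|^q\le N\big(r^{q-2}+e^{-1/(Nr^2)}\big)\cD\le Nr^{2d+6}\cD .
\end{equation}
By \eqref{m2}, $m_{r/2}(|y|>3/2)\le Ne^{-3/(4r)}$. Therefore
\begin{equation}\label{z2}
\bE\int|z(t_0-r^2/4,y)|^q\,m_{r/2}(dy)\le Nr^{2d+6}\cD .
\end{equation}

\emph{Step 4. Iteration.} Put $I(r)=\big[r^{-2d-6}\,\bE\,\cO_r(v(t_0-r^2))\big]^{1/q}$. The functional $\cO_r^{1/q}$ is a seminorm. Thus Minkowski's inequality, Theorem \ref{decay} for $w$, and \eqref{z2} yield
$$
I(r/2)\le2^{-1/q}I(r)+N\cD^{1/q}.
$$
Also $I(1/2)\le N\cD^{1/q}$ by \eqref{mom}. It follows that $I(r)\le N\cD^{1/q}$ for $r=2^{-k}$, $k\ge1$.

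\emph{Step 5. Increments.} For such an $r$, let $c$ be the minimizer in $\cO_r(v(s))$. Let $X=(t,x)\in\bar Q'$ satisfy $|x-x_0|\le r$ and $0\le t_0-t\le r^2/2$. By Lemma \ref{hyp}(i), \eqref{m1} and Step 4,
$$
\bE|w(X)-c|^q\le N\,\bE\,\cO_r(v(s))\le Nr^{2d+6}\cD .
$$
By \eqref{z1}, the same bound holds for $u(X)-c$. This applies in particular to $X_0=(t_0,x_0)$. Take the smallest dyadic $r\le1/2$ allowed for $X$, or use \eqref{mom} if there is none. We obtain
$$
\bE|u(X)-u(X_0)|^q\le N|X-X_0|^{d+3}\,\cD\qquad\text{for all }X,X_0\in\bar Q' .
$$
Kolmogorov's criterion in $\fR^{d+1}$ \cite[Section 1.4]{Ku} and \eqref{mom} now give $\bE\|u\|^q_{C^\alpha(Q')}\le N\cD$ for every $\alpha<2/q$. Taking $\alpha=1/q$ completes the proof. \qed

\section{Random leading coefficients}

\subsection{Proof of Theorem \ref{thm2}}

We use two known results. The first is stochastic maximal regularity \cite[Theorems 5.1 and 7.2]{Kr99}. Let $\tilde\sigma$ be predictable and Lipschitz in $x\in\fR^d$, and suppose that the pair $(\delta^{-1}I,\tilde\sigma)$ satisfies \eqref{par}. For $m\ge4d+8$, the problem
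\begin{equation}\label{aux}
dv=\delta^{-1}\Delta v\,dt+(\tilde\sigma^{ik}v_{x^i}+\tilde g^k)\,dW^k_t,\qquad v(s)=0,
\end{equation}
has a unique solution on $[s,2]\times\fR^d$, and
\begin{equation}\label{smr}
\bE\|v\|^m_{L_m((s,2);W^2_m)}+\bE\|v\|^m_{C^{1/10}([s,2];C^1)}\le N\,\bE\|\tilde g\|^m_{L_m((s,2);W^1_m)} .
\end{equation}
Here $N$ depends on $d,\delta,m$ and the Lipschitz constant of $\tilde\sigma$. The second term comes from the embedding of the solution space into $C^{1/5-1/m}([s,2];H^{3/2}_m)$. If $\tilde\sigma$ and $\tilde g$ are smooth in $x$, so is $v$.

The second is the Krylov--Safonov theorem with unbounded drift; see the H\"older estimate and the local maximum principle in \cite{KST}. Put $p_1=2d+4$. Let $U\in W^{1,2}_{p_1}((0,2)\times B_2)$ satisfy $U_t=A:U_{yy}+b\cdot U_y+F$, where $\frac\delta4I\le A\le\frac4\delta I$ and $\|b\|_{L_{p_1}}\le1$. Then
\begin{equation}\label{ks}
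\|U\|_{C^{\alpha_0}((1,2)\times B_1)}\le N\big(\|U\|_{L_{p_1}}+\|F\|_{L_{p_1}}\big),
\end{equation}
where $\alpha_0\in(0,1)$ and $N$ depend only on $d$ and $\delta$.

\emph{Step 1. Reductions.} Mollify $u$, $a$ and $\sigma$ in $x$ alone, and define $f_n,g_n$ by \eqref{moll}. Since $\sigma$ is Lipschitz, both $g_n\to g$ and $(g_n)_x\to g_x$ in $L_p(\Omega\times(0,2)\times B_{7/2})$. As in Section 4, we may therefore assume that all fields are smooth in $x\in B_{7/2}$.

Choose $\zeta\in C_0^\infty(B_{7/2})$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_3$. Put $\tilde\sigma=\zeta\sigma$ and $\tilde\Sigma=\zeta^2\Sigma$. Let $v$ solve \eqref{aux} with $s=0$ and $\tilde g=\zeta g$. In $B_3$, the field $w=u-v$ satisfies
$$
dw=(a:w_{xx}+\tilde f)\,dt+\sigma^{ik}w_{x^i}\,dW^k_t,\qquad\tilde f=f+(a-\delta^{-1}I):v_{xx}.
$$
In view of \eqref{smr}, it remains to estimate $w$ in terms of the $L_p$-norms of $w$ and $\tilde f$.

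\emph{Step 2. Removing the noise.} For $s\in[0,2)$ and $l=1,\dots,d$, let $\chi^l_s$ solve \eqref{aux} with $\tilde g=\tilde\sigma^l$. Then $\Phi(t,x)=x+\chi_s(t,x)$ satisfies
$$
d\Phi=\delta^{-1}\Delta\Phi\,dt+\tilde\sigma^{ik}\Phi_{x^i}\,dW^k_t .
$$
Let $\tau_s$ be the first time at which $\|\chi_s(t)\|_{C^1}\ge1/2$, or $2$ if there is no such time. For $s\le t\le\tau_s$, the map $\Phi(t,\cdot)$ is a bi-Lipschitz diffeomorphism of $\fR^d$. For these $t$ define the vector field $\beta$ by
$$
\beta^i\Phi^l_{x^i}=-(\delta^{-1}I-\tilde\Sigma):\Phi^l_{xx},\qquad l=1,\dots,d,
$$
and let $Y$ solve
$$
dY^i=\big(\beta^i+\tilde\sigma^{jk}\tilde\sigma^{ik}_{x^j}\big)(t,Y)\,dt-\tilde\sigma^{ik}(t,Y)\,dW^k_t,\qquad Y_s=y .
$$
If a smooth field $V$ satisfies $dV=F\,dt+\tilde\sigma^{ik}V_{x^i}\,dW^k_t$, then the It\^o--Wentzell formula \cite[Section 3.3]{Ku} gives
$$
dV(t,Y_t)=\big(F-\tilde\Sigma:V_{xx}+\beta\cdot V_x\big)(t,Y_t)\,dt .
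$$
Taking $V=\Phi^l$, we get $\Phi(t,Y_t)=y$. In particular, $Y_t\in B_{5/2}$ if $y\in B_2$. Now take $V=w$ and define $U$ by $w(t,x)=U(t,\Phi(t,x))$. By the chain rule and the choice of $\beta$, almost surely
\begin{equation}\label{pde}
U_t=A:U_{yy}+b\cdot U_y+\tilde f\qquad\text{in }(s,\tau_s)\times B_2,
\end{equation}
where
$$
A^{lm}=(a-\Sigma)^{ij}\Phi^l_{x^i}\Phi^m_{x^j},\qquad b^l=(a-\delta^{-1}I):(\chi_s^l)_{xx} .
$$
The fields $A,b,\tilde f$ are evaluated at $x=\Phi^{-1}(t,y)$. Note that $\frac\delta4I\le A\le\frac4\delta I$.

\emph{Step 3. A random scale.} Put
\begin{gather*}
Z_s=\|\chi_s\|_{C^{1/10}([s,2];C^1)}+\|(\chi_s)_{xx}\|_{L_{p_1}((s,2)\times B_4)},\\
Z=1+\sup_{n\ge1}\ \max_{0\le j<2\cdot4^n}2^{-n/10}Z_{j4^{-n}} .
\end{gather*}
By \eqref{smr}, every moment of $Z_s$ is bounded uniformly in $s$. Since $\sum_n4^n2^{-nm/10}<\infty$ for $m>20$, every moment of $Z$ is bounded by a constant depending on its order and on $d,\delta,K$.

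Let $c=c(d,\delta)>0$ be small, and let $r$ be the largest dyadic number with $r\le1/4$ and $r^{1/10}Z\le c$. Then $r^{-1}\le NZ^{10}$. Let $s\in[1-r^2,2-2r^2]$ be a multiple of $r^2$. Then $Z_s\le r^{-1/10}Z$. Since $\chi_s(s)=0$, on $[s,s+2r^2]$ we have
$$
\|\chi_s(t)\|_{C^1}\le(2r^2)^{1/10}Z_s\le2c<\tfrac12,\qquad r^{1/2}\|b\|_{L_{p_1}}\le Nr^{2/5}Z\le Nc\le1 .
$$
So \eqref{pde} holds on $(s,s+2r^2)\times B_2$. After parabolic rescaling by $r$, its drift has $L_{p_1}$-norm at most $1$.

Apply \eqref{ks} on the cylinders $(s,s+2r^2)\times(y_0+B_{2r})$ with $y_0\in B_{3/2}$. This gives
$$
\|U\|_{C^{\alpha_0}([s+r^2,s+2r^2]\times B_{3/2})}\le Nr^{-N}\big(\|w\|_p+\|\tilde f\|_p\big),
$$
where the norms on the right are those of $L_p((0,2)\times B_3)$. The map $\Phi$ sends $B_1$ into $B_{3/2}$ and has $C^{1/10}$-norm at most $Nr^{-1/10}Z$ there. The $r^{-2}$ intervals $[s+r^2,s+2r^2]$ cover $[1,2]$. Hence, with $\alpha=\alpha_0/10$,
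$$
\|w\|_{C^\alpha(Q')}\le NZ^N\big(\|w\|_p+\|\tilde f\|_p\big)\qquad\text{almost surely.}
$$
Raise this to the power $p/2$ and apply the Cauchy--Schwarz inequality in $\omega$. Together with \eqref{smr} for $v$, this proves the theorem. \qed

\subsection{Proof of Theorem \ref{thm3}}

Let $V\in C^1(\fR)$ be the $4$-periodic function with $V(1)=V'(0)=0$, $V''=1$ on $[-1,1)$ and $V''=-1$ on $[1,3)$. Then $|V|\le1$, $|V'|\le1$ and $|V''|=1$. For $k\ge1$ and $0<\eta\le\frac12\min\bar u_{x^1}$, put
$$
v(t,x)=\frac\eta k\,V\big(k(x^1+\sqrt2\,W^1_t)\big),\qquad u=\bar u+v .
$$
Pairing $v$ with a test function and using It\^o's formula, we find
$$
du=(\bar u_t+v_{x^1x^1})\,dt+\sqrt2\,v_{x^1}\,dW^1_t .
$$
The point of the construction is that $|v_{x^1}|\le\eta$ is small, while $|v_{x^1x^1}|=\eta k$ is large everywhere. When $\eta k>\max|\bar u_{x^1x^1}|$, define
$$
a=I+\frac{\bar u_t-\Delta\bar u}{\bar u_{x^1x^1}+v_{x^1x^1}}\,e_1\otimes e_1,\qquad
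\sigma^{11}=\frac{\sqrt2\,v_{x^1}}{\bar u_{x^1}+v_{x^1}},
$$
and let all other components of $\sigma$ vanish. These coefficients are Borel functions of $(t,x,W^1_t)$, so they are predictable. By construction,
$$
a:u_{xx}=\bar u_t+v_{x^1x^1},\qquad\sigma^{11}u_{x^1}=\sqrt2\,v_{x^1}.
$$
Since $u$, $u_x$ and $u_{xx}$ are bounded, $u$ is a $W^2_p$-solution with $f=g=0$ for every $p<\infty$.

There is a constant $N_0$, depending only on $\bar u$, such that
$$
|\sigma|\le N_0\eta,\qquad|\sigma(t,x)-\sigma(t,y)|\le N_0\eta\min(1,k|x-y|).
$$
Choose $\eta=\varkappa(1/k)/N_0$. Because $\varkappa$ is concave and nondecreasing, we have $\varkappa(1/k)\min(1,kr)\le\varkappa(r)$. So $\sigma$ has the required modulus. As $k\to\infty$, we have $\eta\to0$ and $\eta k\to\infty$. Hence $u\to\bar u$, $\sigma\to0$ and $a\to I$ uniformly. Any large $k$ gives the theorem. \qed

\section{Application to nonlinear SPDEs}

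Since Theorem \ref{thm1} allows any predictable $\sigma$, it covers noise that is nonlinear in the gradient. Consider
\begin{equation}\label{nl1}
du=\big(a^{ij}(t,x)u_{x^ix^j}+f\big)\,dt+H^k(\omega,t,x,u,u_x)\,dW^k_t ,
\end{equation}
where $H$ is predictable and Borel, but need not be continuous in any variable.

\begin{corollary}
Let $a$ be nonrandom and measurable, with $\delta I\le a\le\delta^{-1}I$. Suppose that
$$
|H(\omega,t,x,z,\xi)|\le\big(2a^{ij}\xi^i\xi^j-2\delta|\xi|^2\big)^{1/2}+g_0(\omega,t,x),
$$
where $0\le g_0\in L_p(\Omega\times Q)$ and $p,q$ are as in Theorem \ref{thm1}. Then every $W^2_p$-solution of \eqref{nl1} satisfies the estimate of that theorem, with $g_0$ in place of $g$.
\end{corollary}

\begin{proof}
Evaluate $H$ along the solution, and put $b=(a-\delta I)u_x$ and $e=b\cdot u_x\ge0$. Let $\tilde H$ be the projection of $H$ onto the ball of radius $\sqrt{2e}$ in $l_2$. Define $g=H-\tilde H$, and $\sigma^{ik}=b^i\tilde H^k/e$, with $\sigma=0$ where $e=0$. Then $H=\sigma\cdot u_x+g$ and $|g|\le g_0$. Where $e>0$, the Cauchy--Schwarz inequality gives
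$$
\tfrac12|\sigma\cdot\xi|^2\le(b\cdot\xi)^2/e\le(a-\delta I)^{ij}\xi^i\xi^j .
$$
Thus \eqref{par} holds and Theorem \ref{thm1} applies.
\end{proof}

A nonlinearity in the Hessian produces a random $a$, so it falls under Theorem \ref{thm2}. Consider
\begin{equation}\label{nl2}
du=F(\omega,t,x,u_{xx})\,dt+(\sigma^{ik}u_{x^i}+g^k)\,dW^k_t ,
\end{equation}
where $F$ is predictable and Borel. For a symmetric matrix $M$, let $M_+$ and $M_-$ be its positive and negative parts.

\begin{corollary}
Suppose that $\sigma$ is predictable, and that $|\sigma|$ and its Lipschitz constant in $x$ are at most $K$. Suppose also that for all symmetric $M$,
$$
\delta\operatorname{tr}M_+-\delta^{-1}\operatorname{tr}M_-\le F(M)-F(0)-\Sigma:M\le\delta^{-1}\operatorname{tr}M_+-\delta\operatorname{tr}M_- .
$$
Let $p\ge4d+8$ and $F(0),g,g_x\in L_p(\Omega\times Q)$. Then every $W^2_p$-solution of \eqref{nl2} satisfies the estimate of Theorem \ref{thm2}, with $f=F(0)$ and $\alpha=\alpha(d,\delta,K)$.
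\end{corollary}

\begin{proof}
Let $\Pi$ be the spectral projection onto the positive part of $u_{xx}$. By hypothesis, $F(u_{xx})-F(0)-\Sigma:u_{xx}=B:u_{xx}$ for a predictable convex combination $B$ of $\delta\Pi+\delta^{-1}(I-\Pi)$ and $\delta^{-1}\Pi+\delta(I-\Pi)$. The matrix $a=B+\Sigma$ satisfies \eqref{par} with $(\delta^{-1}+K^2)^{-1}$ in place of $\delta$. Now apply Theorem \ref{thm2}.
\end{proof}

\end{document}
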